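# Generic asymptotic stability of NLS ground states without a Fermi golden rule hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider ground states of nonlinear Schrödinger equations with a radial potential and any number of internal modes. In dimensions $d\ge3$, under linear spectral hypotheses, we prove asymptotic stability in $H^1$ unless there is a formal periodic solution that is localized to every order. We show that generic nonlinearities have no such formal solutions. For one internal mode, we prove Gang's golden rule formula at every order, together with the Gang–Sigal conjecture that its coefficient is generically nonzero.

## 1. Introduction

Consider
$$i\partial_tu=(-\Delta+V)u-f(|u|^2)u,\qquad x\in\mathbb R^d. \tag{1}$$

### Previous results

Suppose that a ground state of frequency $\lambda$ has one internal mode, of frequency $\varepsilon$, with $N\varepsilon<\lambda<(N+1)\varepsilon$. Following the work of Sigal, Buslaev–Perelman and Soffer–Weinstein for $N=1$, Gang and Sigal [GS] proved asymptotic stability under the *Fermi golden rule* (FGR) hypothesis $\operatorname{Re}Z_{N+1,N}<0$ on a normal form coefficient. Gang [G] expressed this coefficient as a nonpositive quadratic form for $N=2,3$. These papers conjecture that the formula holds for all $N$, and that the FGR holds generically.

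Cuccagna [C] proved the semidefiniteness at all orders and for any number of modes. He obtained asymptotic stability in $H^1(\mathbb R^3)$, assuming strict definiteness and nonresonance between the internal frequencies. See also [CMi] and the refined profile proof in [CM2]. In all these theorems the FGR is a hypothesis.

Genericity of the FGR is known for small solutions, for instance for Klein–Gordon equations [BC]. For solitons, the survey [CM1] records it as unproved outside special situations. It has since been verified for particular one-dimensional equations with $N=1$ [M, R, CM3]. For $N=2$ it holds for generic pure powers on the line under a numerically supported assumption [CM4], where $N=3$ is left open.

### Setting

Let $V$ be a real radial Schwartz function, and let $f\in C^\infty(\mathbb R;\mathbb R)$ with $f(0)=0$. All functions are invariant under a fixed closed subgroup $G\subset O(d)$, which may be trivial. For the dynamical results we assume
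$$d\ge3,\qquad |f(s)|+|sf'(s)|\le Cs^{\beta_0}\quad(s\ge1),\qquad 0<\beta_0<\tfrac2{d-2}. \tag{2}$$

Put $\Sigma_a^s=e^{-a\langle x\rangle}H^s$. Let $\mathcal E$ be the space of functions that have a finite spherical harmonic expansion and lie in $\bigcap_s\Sigma_a^s$ for some $a>0$. The pairing $\langle A,B\rangle=\int A\cdot B$ is bilinear.

A *ground state* of frequency $\lambda>0$ is a positive radial $\phi\in\mathcal E$ with $L_-\phi=0$, where
$$L_-=-\Delta+V+\lambda-f(\phi^2),\qquad L_+=L_--2f'(\phi^2)\phi^2.$$
For $U=(u,v)$ and $\sigma_3=\operatorname{diag}(1,-1)$, put
$$\mathcal F_\lambda(U)=\sigma_3\big(-\Delta+V+\lambda-f(uv)\big)U.$$
This is defined when $v=\bar u$ and, by Taylor expansion, on formal series centred at $\Phi_0=(\phi,\phi)$. The linearization is
$$H=D\mathcal F_\lambda(\Phi_0)=H_0+A,\qquad H_0=\sigma_3(-\Delta+\lambda),$$
where $\sigma_3A$ is a real symmetric Schwartz matrix. Write $R(\tau)=(H_0-\tau-i0)^{-1}$. The usual linear hypotheses are:

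* **(H1)** $L_+$ has exactly one negative eigenvalue and no kernel, and $\langle L_+^{-1}\phi,\phi\rangle<0$.
* **(H2)** $H$ has finitely many eigenvalues in $(-\lambda,\lambda)$ and no other real eigenvalues. If $d\ge3$, the thresholds are not resonances: $I+AR(\pm\lambda)$ is injective on the Schwartz space $\mathcal S$.

We use the following standard consequences of (H1) [W, GSS, C]. The ground state lies on a smooth branch $\phi_\omega$ with $\partial_\omega\|\phi_\omega\|_2^2>0$, and under (2) it is orbitally stable in $H^1$. The generalized kernel of $H$ is spanned by $\sigma_3\Phi_0$ and $\partial_\omega\Phi_0$. Positive eigenvalues are semisimple, and their eigenfunctions satisfy $\langle\sigma_3W,\bar W\rangle>0$.

Let $\varepsilon_1,\dots,\varepsilon_n$ be the eigenvalues in $(0,\lambda)$, repeated by multiplicity, with a basis of real eigenfunctions $\xi_j$. We use two further linear conditions:

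* **(H3)** $\lambda\notin\Gamma:=\sum_j\mathbb Z\varepsilon_j$.
* **(T)** No eigenfunction with eigenvalue in $(0,\lambda)$ is $O(\phi)$ at infinity.

**Definition.** A *formal breather* consists of $\nu>0$ with $\lambda\notin\nu\mathbb N$ and a formal series $U=\Phi_0+\sum_{k\ge1}\zeta^kW_k\ne\Phi_0$, with $W_k\in\mathcal E$, such that $\nu\zeta\partial_\zeta U=\mathcal F_\lambda(U)$.

One should think of $\zeta=e^{-i\nu t}$. Coefficient by coefficient, the equation reads
$$(H-k\nu)W_k+\mathcal N_k(W_1,\dots,W_{k-1})=0. \tag{3}$$

### New results

**Theorem 1.** Assume (2) and (H1)–(H3), and suppose that $\phi$ has no formal breather. Then $\phi$ is asymptotically stable. That is, if $\|u(0)-\phi\|_{H^1}$ is small, the solution is global and there are $\theta(t)$, $\omega_+$ and $\eta_+\in H^1$ such that
$$\|u(t)-e^{i\theta(t)}\phi_{\omega_+}-e^{it\Delta}\eta_+\|_{H^1}\to0\qquad(t\to\infty).$$

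For one mode, the FGR says that (3), with $\nu=\varepsilon$ and $W_1=\xi_1$, is unsolvable at $k=N+1$. Theorem 1 needs only unsolvability at *some* $k$. It also allows arbitrary resonances between the $\varepsilon_j$.

Now fix $f_0$ and $s_0>0$. Let $\mathcal D$ be the Fréchet space of real smooth functions supported in $[0,s_0]$. "For generic $f$" means for $f=f_0+p$, with $p$ in a residual subset of $\mathcal D$.

**Theorem 2.** Let $d\ge1$.

(a) Let $V_h$ be a smooth finite-dimensional family of potentials. For generic $f$, simultaneously for **all** $h$ and **all** $\lambda$, no ground state satisfying (H1), (H2) and (T) has a formal breather.

(b) Fix $V$ and $\lambda$. For generic $f$, every ground state of frequency $\lambda$ that satisfies (H1) and (H2) also satisfies (H3) and (T).

**Corollary 3.** Let $f_0$ satisfy (2), and fix $V$.

(a) Fix $\lambda$. For generic $f$, every ground state of frequency $\lambda$ satisfying (H1) and (H2) is asymptotically stable.

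(b) Let $V_h(x)=V(hx)$. For generic $f$, the following holds for all $h>0$ and all $\lambda$. Suppose a ground state satisfies (H1) and (H2), and its internal modes are nonradial and share one frequency $\varepsilon$ with $\lambda/\varepsilon\notin\mathbb N$. Then it is asymptotically stable.

Part (b) covers the spectral configuration of the trapped solitons in [G, GS]. It requires no FGR and no weighted norm on the data. With $G$ trivial, it requires no symmetry of the data.

**Theorem 4.** Let $d\ge1$, assume (H1)–(H3) with $n=1$, and let $N\varepsilon<\lambda<(N+1)\varepsilon$. Solve (3) for $k\le N$ with $\nu=\varepsilon$ and $W_1=\xi$, and put $F=\mathcal N_{N+1}$. Then
$$\operatorname{Re}Z_{N+1,N}=-\frac{N+1}{\langle\sigma_3\xi,\xi\rangle}\operatorname{Im}\big\langle\sigma_3(H-(N+1)\varepsilon-i0)^{-1}F,F\big\rangle\le0. \tag{4}$$
For fixed $V,\lambda$ and generic $f$, the inequality is strict for every such ground state.

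The sign in (4) is essentially contained in [C]. The main new assertion of Theorem 4 is the generic strictness.

**Scope.** We do not treat nonradial potentials or moving solitons, although $V=0$ is allowed with, for example, even data. Condition (H3) is imposed at all orders, whereas [C, CM2] impose it up to a finite order. We do not decide the FGR for any prescribed nonlinearity.

## 2. Linear estimates

Fix an orthonormal basis of real $G$-invariant spherical harmonics $Y$; for $d=1$ these are parities. The *sector* of $Y$ consists of the functions $w(r)Y(x/r)$, where $r=|x|$. The operator $H$ preserves sectors, and $H^T=\sigma_3H\sigma_3$.

Put $\kappa_0=\sqrt\lambda$ and $k_\pm=\sqrt{\lambda\pm\mu}$, with $\operatorname{Re}k_\pm\ge0$. For real $\mu\neq0,\pm\lambda$, the radial equation $Hw=\mu w$, written for $r^{(d-1)/2}w$, is an integrable perturbation at infinity of a constant coefficient system with distinct exponents. By Levinson's theorem [CL, Ch. 3, §8] it has a fundamental system
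$$r^{-\frac{d-1}2}e^{\pm k_-r}\big((1,0)+o(1)\big)Y,\qquad r^{-\frac{d-1}2}e^{\pm k_+r}\big((0,1)+o(1)\big)Y. \tag{5}$$
The scalar analogue holds for $L_--\mu$. In particular $\phi\sim cr^{-(d-1)/2}e^{-\kappa_0r}$, and $\xi_j\in\mathcal E$.

**Lemma 5.** Let $\mu\ne\pm\lambda$ be real, let $a>0$ with $a\ne\operatorname{Re}k_\pm$, and let $s\ge0$ be an integer. In each sector, $H-\mu:\Sigma_a^{s+2}\to\Sigma_a^s$ is Fredholm. Its index is minus the number of signs for which $\operatorname{Re}k_\pm<a$.

If (H2) holds, $|\mu|>\lambda$ and $a<\kappa_0$, the operator is injective. Its range is the annihilator of a bounded real solution $e_{\mu,Y}$ of $H^Te=\mu e$. For $\mu>\lambda$,
$$e_{\mu,Y}=r^{-\frac{d-1}2}\big((\cos(r\sqrt{\mu-\lambda}+\vartheta),0)+o(1)\big)Y. \tag{6}$$

*Proof.* Since $A$ is compact, it suffices to compute the index of the injective operator $-\Delta+k^2$. If $k>a$, its Green function shows that it is invertible.

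Suppose $\operatorname{Re}k<a$, and let $j$ be the regular homogeneous solution in the sector. The condition $\langle g,j\rangle=0$ is necessary for solving $(-\Delta+k^2)w=g$. If it holds, variation of constants gives a regular solution with
$$r^{\frac{d-1}2}|w(r)|\lesssim\int_r^\infty e^{(\rho-r)\operatorname{Re}k}\rho^{\frac{d-1}2}|g(\rho)|\,d\rho\qquad(r\ge1).$$
Young's inequality and elliptic regularity give $w\in\Sigma_a^{s+2}$. So the index is $-1$.

In the second assertion, injectivity follows from (H2), so the cokernel is a line. Its generator has no exponentially growing component in (5), because $a<\kappa_0$. Its oscillating component is nonzero by (H2). ∎

Let $P_d$ be the Riesz projection of $H$ for all eigenvalues in $(-\lambda,\lambda)$. Put $\mathcal C(u,v)=(\bar v,\bar u)$, so that $\mathcal CH=-H\mathcal C$.

For $|\mu|>\lambda$, choose in each sector a function in $\mathcal E\cap\ker P_d$ that pairs nontrivially with $e_{\mu,Y}$. This is possible because $\operatorname{Ran}P_d\subset(H-\mu)\mathcal E$. Let $\mathcal Y_\mu$ be the span of these functions, arranged so that $\mathcal Y_{-\mu}=\mathcal C\mathcal Y_\mu$. Then
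$$\mathcal E=(H-\mu)\mathcal E\oplus\mathcal Y_\mu,\qquad \mathcal Y_\mu\cap(H-\mu)\mathcal S=\{0\}. \tag{7}$$

Put $X_\pm=\langle x\rangle^{\mp d}H^1$. For $|\tau|>\lambda$, let $\gamma_\tau:X_+\to L^2(S^{d-1})$ be the spectral representation of $H_0$. It is a multiple of the restriction to the sphere of radius $\sqrt{|\tau|-\lambda}$ of the Fourier transform of the first component ($\tau>0$) or the second ($\tau<0$). It is norm continuous in $\tau$. The next lemma is Agmon's classical argument.

**Lemma 6.** Assume (H2) and $|\mu|>\lambda$. Then $I+AR(\mu)$ is invertible on $X_+$. For $g\in\mathcal S$, put $S=(I+AR(\mu))^{-1}g$ and $w=R(\mu)S=:(H-\mu-i0)^{-1}g$. Then
$$\operatorname{Im}\langle\sigma_3w,\bar g\rangle=\pi\operatorname{sgn}(\mu)\|\gamma_\mu S\|^2,$$
and this vanishes exactly when $g\in(H-\mu)\mathcal S$.

*Proof.* Let $S+AR(\mu)S=g$. Elliptic regularity gives $S\in\mathcal S$. The identity holds because $\langle\sigma_3w,\overline{Aw}\rangle$ is real.

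If $\gamma_\mu S=0$, division in Fourier space gives $w\in\mathcal S$, and $g=(H-\mu)w$. For $g=0$, this and (H2) prove injectivity. Invertibility follows because $AR(\mu)$ is compact. Conversely, if $g=(H-\mu)w'$ with $w'\in\mathcal S$, then $S=(H_0-\mu)w'$, so $\gamma_\mu S=0$. ∎

The next lemma says that a bounded solution cannot be forced resonantly for long. It allows us to use orbital stability in place of a sign computation, in the spirit of [CMi]. The treatment of the phase $\alpha(t)$ follows an idea of Beceanu [B]. Put $q=2d/(d-2)$.

**Lemma 7.** Let $d\ge3$ and assume (H2). Fix finitely many $\mu$ with $|\mu|>\lambda$, and a finite-dimensional subspace of each $\mathcal Y_\mu$. There are $\alpha_0,C>0$, independent of $T$, with the following property.

Let $\eta\in C([0,T];H^1)$ satisfy $P_d\eta=0$ and
$$i\eta_t=(H+\alpha(t)\sigma_3)\eta+\sum_\mu g_\mu+F,$$
where $\alpha$ is real and continuous, $|\alpha|\le\alpha_0$, and the $g_\mu$ are $C^1$ with values in the chosen subspaces. Then
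$$\|\eta\|_{L^2W^{1,q}}+\sum_\mu\|g_\mu\|_{L^2_t}\le CB,$$
where
$$B=\|\eta\|_{L^\infty H^1}+\|F\|_{L^2W^{1,q'}}+\sum_\mu\big(\|g_\mu\|_{L^\infty_t}+\|(\partial_t+i\mu)g_\mu\|_{L^2_t}\big).$$

*Proof.* Extend all functions by zero outside $[0,T]$. Put $g=\sum g_\mu$, $Q=\sum\|g_\mu\|_{L^2_t}$ and $S=A\eta+g$, and write $\|S\|=\|S\|_{L^2X_+}$. Let
$$U(t,s)=e^{-i(t-s)H_0-i\sigma_3\int_s^t\alpha},\qquad \mathcal I_\alpha S=-i\int_{-\infty}^tU(t,s)S(s)\,ds.$$
For all $t\in\mathbb R$,
$$\eta=1_{t\ge0}U(t,0)\eta(0)-1_{t>T}U(t,T)\eta(T)+\mathcal I_\alpha F+\mathcal I_\alpha S.$$
Each component of $U$ is a free Schrödinger group times a phase. The endpoint Strichartz estimates [KT] therefore bound the first three terms by $CB$ in $L^2W^{1,q}\subset L^2X_-$, and the last by $C\|S\|$.

The dispersive estimate gives $\|e^{-itH_0}\|_{X_+\to X_-}\lesssim\langle t\rangle^{-d/2}$. Hence
$$\|U(t,s)-e^{-i(t-s)H_0}\|_{X_+\to X_-}\lesssim\langle t-s\rangle^{-d/2}\min(1,\alpha_0|t-s|). \tag{8}$$
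The integral $\delta$ of the right side tends to $0$ with $\alpha_0$. So $\eta=h+\mathcal I_0S$, with $\|h\|_{L^2X_-}\lesssim B+\delta\|S\|$.

Take the Fourier transform $\hat S(\tau)=\int e^{i\tau t}S\,dt$. Then $\hat\eta=\hat h-R(\tau)\hat S$. Since $P_d\eta=0$, we get
$$(I+A'R(\tau))\hat S=\hat g+A'\hat h \tag{9}$$
both for $A'=A$ and for $A'=\tilde A:=A-(H+i)P_d$.

*Upper bound for $\eta$.* The operators $\tilde AR(\tau)$ are compact on $X_+$. As Fourier transforms of an integrable kernel, they are norm continuous in $\tau$ and tend to $0$ as $|\tau|\to\infty$.

Suppose $(I+\tilde AR(\tau))S_0=0$, and put $w=R(\tau)S_0$. Then $(H-\tau)w=(H+i)P_dw$, and applying $P_d$ gives $P_dw=0$. So $(I+AR(\tau))S_0=0$, and $S_0\in\mathcal S$. If $|\tau|<\lambda$, then $w\in\ker(H-\tau)\cap\ker P_d=\{0\}$. If $|\tau|\ge\lambda$, then $S_0=0$ by (H2) or Lemma 6.

Thus $I+\tilde AR(\tau)$ is uniformly invertible on the real line. For small $\alpha_0$, (9) gives
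$$\|S\|+\|\eta\|_{L^2W^{1,q}}\lesssim B+Q,\qquad \|h\|_{L^2X_-}\lesssim B+\delta Q.$$

*Upper bound for $Q$.* Duhamel's formula at time $T$ gives $\|\int U(0,s)S\,ds\|_2\lesssim B$. Expand the square as a double integral and use (8). This yields
$$\int_{|\tau|>\lambda}\|\gamma_\tau\hat S(\tau)\|^2d\tau=\Big\|\int e^{isH_0}S\,ds\Big\|_2^2\lesssim B^2+\delta\|S\|^2.$$
By Lemma 6 and (7), $\gamma_\mu(I+AR(\mu))^{-1}$ is injective on the chosen subspace of $\mathcal Y_\mu$. So $\gamma_\tau(I+AR(\tau))^{-1}$ is bounded below on that subspace for $\tau$ in an interval $I_\mu$ around $\mu$. Take these intervals disjoint.

Integration by parts gives
$$i(\tau-\mu)\hat g_\mu=\big[e^{i\tau t}g_\mu\big]_0^T-\int_0^Te^{i\tau t}(\partial_t+i\mu)g_\mu\,dt,$$
so $\|\hat g_\mu\|_{L^2(\mathbb R\setminus I_\mu)}\lesssim B$. On $I_\mu$, apply $\gamma_\tau(I+AR(\tau))^{-1}$ to (9) with $A'=A$. We obtain $\|\hat g_\mu\|_{L^2(I_\mu)}\lesssim B+\delta^{1/2}Q$. Hence $Q\lesssim B$ for small $\alpha_0$. ∎

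## 3. A profile to all orders

We extend the refined profiles of [CM2] to all orders, leaving only the radiating part of each source in the residual. The *frequency* of a monomial $z^{\mathbf m}\bar z^{\mathbf n}$, $z\in\mathbb C^n$, is $(\mathbf m-\mathbf n)\cdot\varepsilon\in\Gamma$. This grading is fixed and does not vary with $\omega$.

**Proposition 8.** Assume (H1)–(H3). There are formal series $\Phi,\Theta,\Omega,Z,\mathcal R$ in $(z,\bar z)$, each coefficient smooth in $\omega$ near $\lambda$, such that
$$\mathcal F_\omega(\Phi)+\Theta\sigma_3\Phi-iX\Phi=\mathcal R,\qquad X=\Omega\partial_\omega+Z\cdot\partial_z+\bar Z\cdot\partial_{\bar z}. \tag{10}$$
They have the following properties.

1. $\Phi=\mathcal C\Phi$, and its constant term is $(\phi_\omega,\phi_\omega)$. Each coefficient lies in finitely many sectors of some $\Sigma_a^{d+4}$. At $\omega=\lambda$ the coefficients lie in $\mathcal E$, and the linear part is $\sum(z_j\xi_j+\bar z_j\mathcal C\xi_j)$.
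2. $\Theta$ and $\Omega$ are real, are $O(|z|^2)$, and have frequency $0$. The component $Z_j$ has frequency $\varepsilon_j$, and its linear part at $\omega=\lambda$ is $-i\varepsilon_jz_j$.
3. $\mathcal R=\sum_{|\mu|>\lambda}\mathcal R_\mu$, where $\mathcal R_\mu$ has frequency $\mu$ and coefficients in $\mathcal Y_\mu$.

*Proof.* Let $H_\omega$ be the linearization at $\phi_\omega$. Let $\Pi_\mu(\omega)$ be its Riesz projection near an eigenvalue $\mu$ of $H$, and put $\Pi_\mu=0$ for other $\mu$. Define $\Phi_1$ using the vectors $\Pi_{\varepsilon_j}(\omega)\xi_j$. The equation $H_\omega\Phi_1=iX_1\Phi_1$ then defines a linear vector field $X_1$ that preserves frequencies.

In degree $k\ge2$ and frequency $\mu$, equation (10) equates
$$(H_\omega-iX_1)\Phi_k+\Theta_k\sigma_3\Phi_0-i\Omega_k\partial_\omega\Phi_0-i(Z_k\cdot\partial_z+\bar Z_k\cdot\partial_{\bar z})\Phi_1-\mathcal R_k$$
to terms already constructed; here subscripts denote degrees. Those terms lie in finitely many sectors of $\Sigma_a^{d+2}$, for small $a$. Work in these sectors, impose $\Pi_\mu(\lambda)\Phi_k=0$, and treat $\bar Z_k$ as an independent unknown.

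At $\omega=\lambda$, the operator $iX_1$ acts as multiplication by $\mu$, and $|\mu|\ne\lambda$ by (H3). The displayed linear map is then an isomorphism:

* If $|\mu|<\lambda$, then $H-\mu$ is bijective on $\ker\Pi_\mu$, and the scalar unknowns parametrize $\operatorname{Ran}\Pi_\mu$.
* If $|\mu|>\lambda$, this follows from Lemma 5 and the choice of $\mathcal Y_\mu$.

It remains an isomorphism, with smooth inverse, for $\omega$ near $\lambda$. The reality conditions follow from uniqueness. ∎

**Lemma 9.** Suppose that there is no formal breather. Truncate all the series at a sufficiently large degree $K$, and put $\mathcal R_{\mu,j}=(X+i\mu)^j\mathcal R_\mu$. There are $J\ge1$ and $c>0$ such that, for $(\omega,z)$ near $(\lambda,0)$,
$$\sum_\mu\sum_{j\le J}|\mathcal R_{\mu,j}|\ge c|z|^K, \tag{11}$$
$$\mathcal R_{\mu,J}=\sum_{j<J}c_{\mu,j}(\omega,z)\mathcal R_{\mu,j}+O(|z|^{K+1}), \tag{12}$$
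where the $c_{\mu,j}$ are smooth and vanish at $(\lambda,0)$.

*Proof.* *Step 1: the holomorphic part.* Before truncating, set $\omega=\lambda$ and $\bar z=0$. Then $\Theta$, $\Omega$ and $\bar Z$ vanish, because of their frequencies. Write $Z_j=-i\varepsilon_jz_j+B_j(z)$ and $\mathcal R_\mu=P_\mu(z)$. Give $z_j$ the weight $\varepsilon_j$. Then $B_j$ and $P_\mu$ are weighted homogeneous polynomials, of weights $\varepsilon_j$ and $\mu$. The restriction of $\mathcal R_{\mu,j}$ is $P_{\mu,j}=(B\cdot\partial_z)^jP_\mu$.

We claim that the $P_{\mu,j}$ have no common zero $z^0\ne0$. Suppose they do. Since $B_j$ involves only variables of weight less than $\varepsilon_j$, the solution of $\dot z=B(z)$, $z(0)=z^0$, is polynomial in $t$. All derivatives of $P_\mu(z(t))$ vanish at $t=0$, so $P_\mu(z(t))\equiv0$.

Let $b$ be the maximum of $\deg z_j/\varepsilon_j$ over the nonzero components, and put $z_j'=\lim_{t\to\infty}t^{-b\varepsilon_j}z_j(t)$. Then $z'\ne0$, and homogeneity gives
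$$P_\mu(z')=0,\qquad B_j(z')=\lim_{t\to\infty} t^{-b\varepsilon_j}\dot z_j(t)=0.$$

Next choose a homomorphism $\chi:\Gamma\to\mathbb R$ such that $\chi(\varepsilon_i)/\varepsilon_i\ne\chi(\varepsilon_j)/\varepsilon_j$ whenever $\varepsilon_i/\varepsilon_j\notin\mathbb Q$. This excludes only finitely many hyperplanes. After subtracting a multiple of the inclusion $\Gamma\subset\mathbb R$, we may assume $\max_{z_j'\ne0}\chi(\varepsilon_j)/\varepsilon_j=0$.

The scaling $z_j\mapsto e^{t\chi(\varepsilon_j)}z_j$ preserves the zero sets of the $P_\mu$ and $B_j$. Letting $t\to\infty$, we get a common zero $z''\neq0$ supported on commensurable frequencies. Write these as $\varepsilon_j=k_j\nu$, where $\nu>0$ generates the group they span. Then $\lambda\notin\nu\mathbb N$ by (H3). Substituting $z_j=\zeta^{k_j}z_j''$ and $\bar z=0$ in (10) gives a formal breather. This contradiction proves the claim.

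*Step 2: proof of (11).* Let $\rho=\sum|z_j|^{1/\varepsilon_j}$. By compactness of $\{\rho=1\}$, there are $M>\lambda$ and $J_0$ such that
$$\sum_{\lambda<\mu\le M,\ j\le J_0}\rho^{-\mu}|P_{\mu,j}|\ge c>0.$$
Take $K\ge M/\min\varepsilon_j$, so that truncation does not change these polynomials. A monomial of frequency $\mu$ that contains some $\bar z_j$ is $o(\rho^\mu)$. Hence $\mathcal R_{\mu,j}-P_{\mu,j}=o(\rho^\mu)$ as $(\omega,z)\to(\lambda,0)$. For any $J\ge J_0$, the left side of (11) is therefore $\gtrsim\rho^M\gtrsim|z|^K$.

*Step 3: proof of (12).* The operator $D=X+i\mu$ acts on polynomials of frequency $\mu$. Its degree-preserving part $D_1=X_1+i\mu$ is linear over functions of $\omega$ and vanishes at $\omega=\lambda$. The rest raises the order of vanishing in $z$.

Let $\sum a_j(\omega)T^j$ be the characteristic polynomial of $D_1$ in degrees at most $K$. Its nonleading coefficients vanish at $\lambda$. By Cayley–Hamilton, $E=\sum a_jD^j$ raises the order of vanishing whenever that order is at most $K$. So $D^lE^{K+1}\mathcal R_\mu=O(|z|^{K+1})$ for every $l\ge0$.

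Expand this by the Leibniz rule. Since $X$ vanishes at $z=0$, the result is monic in $D$, with lower coefficients vanishing at $(\lambda,0)$. Choosing $l$ for each of the finitely many $\mu$ gives a common $J\ge J_0$. ∎

## 4. Proof of Theorem 1

We use the truncated profile. It satisfies (10) up to an error $O(|z|^{K+1})$ in $\Sigma_a^1$. In this section $o(1)$ denotes a quantity that tends to zero with $\|u(0)-\phi\|_{H^1}$, uniformly in time.

By the local theory [Ca, KT] and orbital stability, $u$ is global and belongs to $L^2_{\rm loc}W^{1,q}$. The implicit function theorem gives $C^1$ functions $\theta,\omega,z$ with
$$(u,\bar u)=e^{i\theta\sigma_3}\big(\Phi(\omega,z)+\eta\big),\qquad P_d\eta=0,\qquad |\omega-\lambda|+|z|+\|\eta\|_{H^1}=o(1).$$
Put $\alpha=\dot\theta-\lambda$ and $m=(m_\theta,m_\omega,m_z)=(\dot\theta-\omega-\Theta,\ \dot\omega-\Omega,\ \dot z-Z)$. Then
$$i\eta_t=(H+\alpha\sigma_3)\eta+\mathcal R+F, \tag{13}$$
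where
$$F=\mathcal N+m_\theta\sigma_3\Phi-i(m_\omega\partial_\omega+m_z\cdot\partial_z+\bar m_z\cdot\partial_{\bar z})\Phi+O(|z|^{K+1})$$
and $\mathcal N=\mathcal F_\lambda(\Phi+\eta)-\mathcal F_\lambda(\Phi)-H\eta$.

**The nonlinear term.** The part of $\mathcal N$ linear in $\eta$ is multiplication by a matrix that is $o(1)$ in $W^{1,d/2}$. For the remainder, consider separately $|\eta|\le1$ and $|\eta|>1$, and use (2). The remainder is bounded by $Cb|\eta|$, and its gradient by $Cb(|\eta|+|\nabla\eta|)$, where
$$b=(|\Phi|+|\nabla\Phi|)\min(|\eta|,1)+\min(|\eta|,1)^2+|\eta|^{4/(d-2)}.$$
Sobolev's inequality gives $\|b\|_{d/2}=o(1)$. Since $1/q'=1/q+2/d$,
$$\|\mathcal N\|_{q'}\le o(1)\|\eta\|_q,\qquad\|\mathcal N\|_{W^{1,q'}}\le o(1)\|\eta\|_{W^{1,q}}.$$

**Modulation.** Apply $P_d$ to (13). The terms $\eta_t$, $H\eta$ and $\mathcal R$ disappear, and the matrix multiplying $m$ is uniformly invertible. Hence
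$$|m|\le o(1)\|\eta\|_q+C|z|^{K+1}.$$
In particular $\alpha=o(1)$.

**Closing the estimates.** On $[0,T]$, let $x_{\mu,j}=\|\mathcal R_{\mu,j}(\omega(t),z(t))\|_{L^2_t}$ and
$$\mathcal M=\|\eta\|_{L^2W^{1,q}}+\sum_\mu\sum_{j\le J}x_{\mu,j}<\infty.$$
By (11), $\||z|^K\|_{L^2}\lesssim\mathcal M$. With (12) and the estimates above, this gives
$$\||z|^{K+1}\|_{L^2}+\|m\|_{L^2}+\|F\|_{L^2W^{1,q'}}+x_{\mu,J}\le o(1)\mathcal M.$$
Along the solution,
$$(\partial_t+i\mu)\mathcal R_{\mu,j}=\mathcal R_{\mu,j+1}+O(|m|).$$
For $1\le j<J$, use this to rewrite one factor in $\int|\mathcal R_{\mu,j}|^2dt$, and integrate by parts. We find
$$x_{\mu,j}^2\le x_{\mu,j-1}\,x_{\mu,j+1}+o(1)(1+\mathcal M)^2.$$
Descending induction from $j=J$ gives $x_{\mu,j}\le o(1)(1+\mathcal M)$ for $1\le j\le J$.

Now apply Lemma 7 with $g_\mu=\mathcal R_\mu$. Here $B\le o(1)(1+\mathcal M)$, so $\mathcal M\le o(1)(1+\mathcal M)$. Thus $\mathcal M=o(1)$, uniformly in $T$.

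**Conclusion.** We have $z\in L^{2K}(0,\infty)$ and $\dot z$ is bounded, so $z\to0$. Also $A\eta+\mathcal R+F\in L^2W^{1,q'}$. The dual Strichartz estimate shows that $U(0,t)\eta(t)$ converges in $H^1$. For the first component, this means $e^{i\theta}\eta_1-e^{it\Delta}\eta_+\to0$ for some $\eta_+\in H^1$.

Since $e^{it\Delta}\eta_+\rightharpoonup0$, conservation of mass gives $\|\phi_{\omega(t)}\|_2^2\to\|u(0)\|_2^2-\|\eta_+\|_2^2$. The mass is strictly monotone along the branch, so $\omega(t)$ converges. ∎

## 5. Genericity

We perturb $f$ at very small densities. Such a perturbation acts far from the origin, where the internal modes are much larger than $\phi$, and its effect can be computed asymptotically.

### 5.1. Transversality

We use the following form of the Sard–Smale argument. Let $\mathcal D^l$ be the Banach space of real $C^l$ functions supported in $[0,s_0]$.

**Lemma 10.** Let $\mathcal G(b,y,p)$ be a $C^1$ map between real Banach spaces, with $b\in\mathbb R^\ell$ and $p\in\mathcal D^l$. Suppose that at some zero of $\mathcal G$, the operator $\partial_y\mathcal G$ is injective and Fredholm, and
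$$\mathcal K=\{p\in\mathcal D:\partial_p\mathcal G\,p\in\operatorname{Ran}\partial_y\mathcal G\}$$
has codimension greater than $\ell$ in $\mathcal D$. Then the $p\in\mathcal D$ that occur in nearby zeros form a nowhere dense subset of $\mathcal D$.

*Proof.* Choose $\mathcal P\subset\mathcal D$ of dimension $\ell+1$ with $\mathcal P\cap\mathcal K=\{0\}$. Write $p=t+p'$, with $t\in\mathcal P$ and $p'$ in a closed complement. Then $\partial_{(y,t)}\mathcal G$ has a bounded left inverse. Compose $\mathcal G$ with it and apply the implicit function theorem. Nearby zeros satisfy $t=\tau(b,p')$ for a $C^1$ function $\tau$.

For $b$ and $p'$ in small closed balls, the points $\tau(b,p')+p'$ form a closed set. This set meets each translate of $\mathcal P$ in a Lebesgue null set, so it has no interior in $\mathcal D$. ∎

In each application below, every configuration to be excluded gives a zero of one of countably many maps on separable spaces, and Lemma 10 applies near that zero. By the Lindelöf property, the exceptional $p$ then form a meagre set.

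Our test perturbations are
$$p_R(s)=P\big(s/\phi(R)^2\big),\qquad P\in C_c^\infty((0,\infty);\mathbb R),\qquad R\to\infty.$$
They belong to $\mathcal D$ for large $R$. On the support of $p_R(\phi^2)$, the variable $t=r-R$ is bounded and $\phi(r)/\phi(R)\to e^{-\kappa_0t}$ uniformly. Put $M(\alpha)=\int P(e^{-2\kappa_0t})e^{\alpha t}dt$. A translation in $t$ gives
$$\int P\big((1+w)e^{-2\kappa_0t}\big)e^{\alpha t}\,dt=(1+w)^{\alpha/(2\kappa_0)}M(\alpha). \tag{14}$$

### 5.2. Tails

Assume (H1) and (H2). Let $W_k=(u_k,v_k)\in\mathcal E$ solve (3) for $k\le m$, with $\lambda\notin\nu\mathbb N$. For $k\nu<\lambda$ put
$$\theta_k=\kappa_0-\sqrt{\lambda-k\nu}>0.$$

**Lemma 11.** Each $v_k$ is $O(\phi)$. For each $k$, either $u_k=O(\phi)$, or $k\nu<\lambda$ and
$$u_k/\phi=e^{\theta_kr}\big(c_k(x/r)+o(1)\big),$$
where $c_k$ is a nonzero finite sum of spherical harmonics.

*Proof.* Write $U=(u,v)$ and $u_0=v_0=\phi$, and let $[\,\cdot\,]_j$ denote the coefficient of $\zeta^j$. Then
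$$(L_-+k\nu)v_k=\sum_{i<k}[f(uv)]_{k-i}\,v_i,\qquad (L_--k\nu)u_k=\sum_{i<k}[f(uv)]_{k-i}\,u_i.$$
By induction, the first right side is $O(e^{-ar}\phi)$ for some small $a>0$. Variation of constants in each sector gives $v_k=O(\phi)$.

Every term of $[f(uv)]_j$, $j\ge1$, contains a factor $v_i$. So the second right side is also $O(e^{-ar}\phi)$, and integration from infinity gives a particular solution that is $O(\phi)$. Its difference from $u_k$ is an exponentially decaying homogeneous solution. The scalar form of (5) finishes the proof. ∎

Let $I$ be the set of $k$ for which $u_k$ is not $O(\phi)$, and put
$$\beta(k)=\max\Big\{\sum_{i\in I}n_i\theta_i:\ n_i\in\mathbb N_0,\ \sum_{i\in I}in_i\le k\Big\}.$$
Call $k$ *good* if $k\nu>\lambda$, the maximizer is unique, and it satisfies $\sum in_i=k$. For good $k$ we have $\beta(k)>\beta(k-1)$.

The derivative of (3) with respect to $f$, in the direction $p$, is $S_k(p)=-\sigma_3[p(uv)U]_k$. Define seminorms
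$$|p|_k=\sum_{i=0}^k\|S_i(p)\|_{\Sigma_a^0}.$$

**Lemma 12.** Let $k\le m$ be good, with maximizer $(n_i)$. Suppose that $\prod c_i^{n_i}\not\equiv0$ and $0<a<\beta(k)-\beta(k-1)$. Then for some $Y$, the functional
$$\Lambda_k(p)=\langle S_k(p),e_{k\nu,Y}\rangle$$
is bounded on $\mathcal D$ by a multiple of $|p|_k$, but not by any multiple of $|p|_{k-1}$.

*Proof.* The first assertion is clear. For the second, write $u=\phi(1+w)$, $v=\phi(1+w')$ and $s=\phi^2/\phi(R)^2$, so that
$$p_R(uv)\,u=\phi\,(1+w)P\big(s(1+w)(1+w')\big),$$
and similarly for $p_R(uv)v$. By Lemma 11, $|S_i(p_R)|\lesssim\phi(R)e^{\beta(i)R}$. Hence
$$|p_R|_{k-1}\lesssim e^{(\beta(k-1)+a-\kappa_0)R}. \tag{15}$$

Let $j=\sum n_i$, and let $P_j(s)$ be the coefficient of $w^j$ in $(1+w)P(s(1+w))$. Since the maximizer is unique, the first component of $S_k(p_R)$ equals
$$-\phi(R)e^{\beta(k)R}\Big(\frac{j!}{\prod n_i!}\prod c_i^{n_i}\,e^{(\beta(k)-\kappa_0)t}P_j(e^{-2\kappa_0t})+o(1)\Big).$$
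Choose $Y$ not orthogonal to $\prod c_i^{n_i}$. Put $\kappa=\sqrt{k\nu-\lambda}$ and $\alpha=\beta(k)-\kappa_0+i\kappa$, and choose $P$ with $M(\alpha)\ne0$. By (6) and (14), for some $c\neq0$,
$$\Lambda_k(p_R)=c\,e^{(\beta(k)-\kappa_0)R}\left(\operatorname{Re}\left[e^{i(\kappa R+\vartheta)}\binom{1+\frac{\alpha}{2\kappa_0}}{j}M(\alpha)\right]+o(1)\right).$$
The binomial coefficient is nonzero because $\alpha\notin\mathbb R$. Comparison with (15) along a suitable sequence $R\to\infty$ proves the lemma. ∎

### 5.3. Proof of Theorem 2(a)

Consider a formal breather. Its first nonzero coefficient is an internal eigenfunction, so $I\neq\emptyset$ by (T). Let $i_*=\max I$. The ratio
$$\frac{\theta_i}{i}=\frac{\nu}{\kappa_0+\sqrt{\lambda-i\nu}}$$
is strictly increasing in $i$. So every large multiple $k=ji_*$ is good. Its maximizer is $n_{i_*}=j$, and $c_{i_*}^j\not\equiv0$.

Let $\mathcal G$ consist of the ground state equation and the equations (3) for $k\le m$. Take $\phi$ real and radial in $\Sigma_a^{d+4}$, and take $W_k\in\Sigma_a^{d+4}$ with harmonics of degree at most $kL$. The target spaces are the corresponding subspaces of $\Sigma_a^{d+2}$. Here $L$ is a large integer and $a$ is a small rational, both chosen after $m$. The map is $C^1$ for $p\in\mathcal D^l$ with $l$ large.

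At the given zero, let $b$ consist of $h,\lambda,\nu$ and the components of the $W_k$ in $\ker(H-k\nu)$. Let $y$ consist of $\phi$ and the components $L^2$-orthogonal to these kernels. By (H2), $\dim b$ is bounded independently of $m$. Choose $m$ so that more than $\dim b$ of the good multiples of $i_*$ are at most $m$.

The operator $\partial_y\mathcal G$ is triangular. Its diagonal entries are $L_+$ and the restrictions of $H-k\nu$, so it is injective and Fredholm. If $p\in\mathcal K$, there is a solution of
$$L_+\dot\phi=p(\phi^2)\phi,\qquad (H-k\nu)\dot W_k+\sum_{i<k}A_{ki}\dot W_i+S_k(p)=0,$$
where $\dot W_0=(\dot\phi,\dot\phi)$ and the $A_{ki}$ are bounded multiplication operators. Lemma 5 with $s=0$ gives inductively $\|\dot W_i\|_{\Sigma_a^0}\lesssim|p|_i$. Pairing the $k$-th equation with $e_{k\nu,Y}$, we obtain
$$|\Lambda_k(p)|\lesssim|p|_{k-1}\qquad(p\in\mathcal K). \tag{16}$$

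For each chosen good $k$, replace $\Lambda_k$ by a real or imaginary part that is unbounded for $|\cdot|_{k-1}$. By Hahn–Banach, $\Lambda_k|_{\mathcal K}$ has an extension $\Lambda_k'$ to $\mathcal D$ that is bounded for $|\cdot|_{k-1}$.

The functional $\Lambda_k-\Lambda_k'$ vanishes on $\mathcal K$. It is bounded for $|\cdot|_k$ but not for $|\cdot|_{k-1}$. Since the seminorms increase with $k$, these functionals are linearly independent. Hence $\operatorname{codim}\mathcal K>\dim b$, and Lemma 10 applies. ∎

### 5.4. Proof of Theorem 2(b)

We use Lemma 10 with $\ell=0$, and take $P\ge0$, $P\not\equiv0$. It suffices to consider real eigenfunctions $W=(u,v)$ in a single sector. Near a given one, $W_*$, normalize them by $\langle W-W_*,W_*\rangle=0$. For the eigenvalue $\varepsilon$ put $k_\pm=\sqrt{\lambda\pm\varepsilon}$. Concavity gives $k_-+k_+<2\kappa_0$.

Linearize $(H-\varepsilon)W=0$ in the direction $p$. Pair with an element $e$ of the cokernel of $H-\varepsilon$ for which $|e||W|$ is bounded. This gives
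$$\dot\varepsilon\,\langle W,e\rangle=-\big\langle p(\phi^2)W+\phi^2p'(\phi^2)(u+v)(1,1),\ \sigma_3e\big\rangle+\langle\dot\phi,O(\phi)\rangle, \tag{17}$$
where $\dot\phi=L_+^{-1}(p(\phi^2)\phi)$. The operator $L_+^{-1}$ is symmetric, and it is bounded on radial functions in $\Sigma_{a'}^0$ for every $a'<\kappa_0$. So for $p=p_R$, the last term is $O(e^{-(\kappa_0+a')R})$ for every $a'<\kappa_0$.

*Condition (T).* Suppose $W=O(\phi)$. Then $W$ is a multiple of the $e^{-k_+r}$ solution in (5). Work with a weight $a\in(k_-,\kappa_0)$ and unknowns $y=(\phi,\varepsilon,W)$. In this space $H-\varepsilon$ has kernel spanned by $W$ and, by Lemma 5, a cokernel of dimension two. The linearization in $y$ is injective because $\varepsilon$ is semisimple.

Choose a real $e\ne0$ in the cokernel with $\langle W,e\rangle=0$. It has no $e^{k_+r}$ component. It is not a multiple of $\sigma_3W$, since $\langle\sigma_3W,W\rangle>0$. Hence
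$$e=r^{-\frac{d-1}2}e^{\pm k_-r}\big((c,0)+o(1)\big)Y,\qquad c\ne0,$$
for one choice of sign. Put $\alpha=\pm k_--k_+\in(-2\kappa_0,0)$. By (14), the right side of (17) for $p=p_R$ is $c'e^{\alpha R}(\alpha M(\alpha)+o(1))$ with $c'\neq0$. The left side is zero. So $p_R\notin\mathcal K$ for large $R$, and (T) holds generically.

*Linear relations.* We may now assume (T). Fix $c\in\mathbb R$ and nonzero integers $m_1,\dots,m_l$. We show that, generically, no distinct internal frequencies satisfy
$$\sum m_j\varepsilon_j=c. \tag{18}$$
Take $\phi$ and $l$ normalized eigenpairs as unknowns, with a small weight, and add (18) to the equations. By (T) and (5), each eigenvalue is simple within its sector. So the linearization is injective and Fredholm.

By (T), each $W$ is asymptotic to a nonzero multiple of the $e^{-k_-r}$ solution. Taking $e=\sigma_3W$ in (17) and using (14), we get
$$\dot\varepsilon=c'e^{-2k_-R}\big((1-k_-/\kappa_0)M(-2k_-)+o(1)\big),\qquad c'\ne0.$$
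The largest frequency dominates, so $\sum m_j\dot\varepsilon_j\ne0$ for large $R$. Thus $p_R\notin\mathcal K$, which proves the claim. Taking $c=\lambda$ and all choices of the $m_j$ gives (H3). ∎

### 5.5. Proof of Corollary 3

Part (a) combines Theorems 1 and 2. For (b), it remains to check (T).

Let $W=(u,v)$ be a real eigenfunction in a nonradial sector, identified with its radial profile. Put $\psi=u+v$ and $\chi=u-v$. Then $L_+\psi=\varepsilon\chi$ and $L_-\chi=\varepsilon\psi$. By (H1) and the positivity of $\phi$, both $L_\pm$ are positive definite Sturm–Liouville operators in this sector. Their inverses therefore have strictly positive kernels.

The operator $L_-^{-1/2}L_+^{-1}L_-^{-1/2}$ has essential spectrum $[0,\lambda^{-2}]$, and its only eigenvalue above this interval is $\varepsilon^{-2}$. So $T=\varepsilon^2L_+^{-1}L_-^{-1}$ is a contraction for the norm $\langle L_-^{-1}g,g\rangle^{1/2}$. This norm is strictly monotone on nonnegative functions.

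From $T\psi=\psi$ we get $T|\psi|\ge|\psi|$, and hence equality. Thus $\psi$ has one sign, and $\chi=\varepsilon L_-^{-1}\psi$ has the same sign. It follows that $|u|\ge|v|$. But by (5), an eigenfunction that is $O(\phi)$ has $u=o(v)$. So (T) holds. ∎

## 6. Proof of Theorem 4

The coefficient $Z_{N+1,N}$ of $z^{N+1}\bar z^N$ in $Z$ is defined by the expansion of [G, GS]. In our notation, one solves (10) with $\mathcal R=0$, modulo $z^{N+2}$ and $\bar z^{N+1}$. Put $\mu=(N+1)\varepsilon$. The only retained monomial with frequency outside $(-\lambda,\lambda)$ is $z^{N+1}$, and its coefficient is taken to be outgoing:
$$\Phi_{N+1,0}=-(H-\mu-i0)^{-1}F.$$
All other sources decay exponentially, and their equations are solved as in Proposition 8.

**The formula.** Work at $\omega=\lambda$. For the monomials $z^j\bar z^k$ with $j,k\le N$, the equations for $\Phi,\Theta,i\Omega,iZ,i\bar Z$ have real coefficients. By induction these unknowns are real. Since $\Omega$ is also real, its coefficients vanish.

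Let $\Phi^a(\bar z)$ be the part of $\Phi$ that is independent of $z$, and put
$$\Xi=\bar z\partial_{\bar z}\Phi^a,\qquad \Psi=\sum_{k=0}^N\bar z^k\operatorname{Im}\Phi_{N+1,k},\qquad \mathcal L=D\mathcal F_\lambda(\Phi^a)+\varepsilon\bar z\partial_{\bar z}.$$
Conjugating (3) gives $\mathcal F_\lambda(\Phi^a)+\varepsilon\bar z\partial_{\bar z}\Phi^a=-\bar z^{N+1}\mathcal CF+O(\bar z^{N+2})$. Applying $\bar z\partial_{\bar z}$, we get
$$\mathcal L\Xi=-(N+1)\bar z^{N+1}\mathcal CF+O(\bar z^{N+2}).$$
The imaginary parts of the coefficients of $z^{N+1}\bar z^k$ in (10) give
$$(\mathcal L-\mu)\Psi=\operatorname{Re}Z_{N+1,N}\,\bar z^N\xi+O(\bar z^{N+1}).$$

Let $\varpi(A,B)=\int(A_1B_2-A_2B_1)$. For $U=(u,v)$ and $L=-\Delta+V+\lambda-f(uv)$,
$$\varpi(D\mathcal F_\lambda(U)A,B)=\int\big[(LA_1)B_2+(LA_2)B_1-f'(uv)(vA_1+uA_2)(vB_1+uB_2)\big].$$
This is symmetric in $A$ and $B$. Therefore
$$\varpi(\mathcal L\Xi,\Psi)+\varpi(\Xi,(\mathcal L-\mu)\Psi)=\varepsilon(\bar z\partial_{\bar z}-N-1)\,\varpi(\Xi,\Psi).$$
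The coefficient of $\bar z^{N+1}$ on the right is zero. For real $A$ we have $\varpi(\mathcal CA,B)=-\langle\sigma_3A,B\rangle$. So the same coefficient on the left gives
$$(N+1)\langle\sigma_3F,\operatorname{Im}\Phi_{N+1,0}\rangle=\operatorname{Re}Z_{N+1,N}\,\langle\sigma_3\xi,\xi\rangle.$$
This is the identity in (4), and the sign follows from Lemma 6. In the real coordinates of [G], the factor $N+1$ becomes $2(N+1)$, matching the constants $6$ and $8$ found there.

**Generic strictness.** The functions $1-\sqrt{1-kx}$, $1\le k\le N$, are analytic on $(\frac1{N+1},\frac1N)$. They are linearly independent, since their branch points are distinct. So their values are linearly dependent over $\mathbb Q$ for only countably many $x$. By §5.4, applied to (18) with $l=1$, we may assume that (T) holds and that $\varepsilon/\lambda$ is none of these values, for any $N$.

Suppose $\operatorname{Re}Z_{N+1,N}=0$. By Lemma 6 and (7), equation (3) then has a solution in $\mathcal E$ for $k=N+1$. The numbers $\theta_1,\dots,\theta_N$ are rationally independent, so the maximizer defining $\beta(N+1)$ is unique. By (T) we have $1\in I$, so the maximizer satisfies $\sum in_i=N+1$. Thus $N+1$ is good.

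Also $\prod c_i^{n_i}\not\equiv0$. For $d\ge2$ this follows from analyticity on the sphere. For $d=1$ it holds because each $W_k$ has a definite parity.

Take the map $\mathcal G$ of §5.3 with $m=N+1$, with $V$ and $\lambda$ fixed, and with no variable $b$. Let $y=(\phi,\nu,W_1,\dots,W_{N+1})$, where $W_1$ is normalized as in §5.4 by rescaling $\zeta$. Since $\varepsilon$ is algebraically simple and is the only positive eigenvalue, $\partial_y\mathcal G$ is injective and Fredholm.

For $p\in\mathcal K$, the linearized equation at $k=1$ gives $|\dot\nu|+\|\dot W_1\|_{\Sigma_a^0}\lesssim|p|_1$. So (16) holds for $k=N+1$, as before. By Lemma 12, $\mathcal K\ne\mathcal D$. Lemma 10 with $\ell=0$ completes the proof. ∎
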